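# Stable Cartesian perfectly matched layers with corners for anisotropic waves in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct perfectly matched layers that enclose a rectangle, corners included, for every two-dimensional constant-coefficient symmetric hyperbolic system without zero wave speeds. This class covers all homogeneous anisotropic elastic media, including those with backward waves in both coordinate directions, for which the classical Cartesian layer is unstable. The layer is a local system with finitely many auxiliary fields. For arbitrary measurable absorption profiles below a fixed threshold, it is reflectionless, and its solutions grow at most polynomially in time, both in the plane and after periodic truncation. The truncation error decays exponentially with the layer width, uniformly on compact bands of nonzero frequencies.

## 1. Introduction

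Waves in seismology, ultrasonic testing and aeroacoustics usually travel through a region much larger than the one that can be meshed. The standard remedy is to surround a rectangle by a perfectly matched layer (PML), introduced by Bérenger [6], which absorbs outgoing waves without reflecting them. The layer consists of two families of strips that overlap in the corners. For long simulations the whole assembly has to be stable. We refer to [10] for a review.

Bécache, Fauqueux and Joly [3] showed that the classical layer is unstable whenever the medium has a backward wave, that is, a wave whose slowness and group velocity have normal components of opposite signs; see also [15]. Many elastic crystals have such waves. Whether these media admit some other stable Cartesian PML has, to our knowledge, remained open.

Several remedies apply in special cases. Changes of variables give stable layers for the linearized Euler equations (Hu [17]) and for scalar anisotropic acoustics (Demaldent and Imperiale [8]). Appelö, Hagstrom and Kreiss [1] formulated a general class of layers with tangential derivatives in the auxiliary equations. The elastic layers of [2, 9] improve stability but do not remove the obstruction of [3], and the multiaxial layer [20] gives up perfect matching. Halla, Kachanovska and Wess [14] studied radial layers for the scalar anisotropic equation. Corners of the classical layer were analyzed by Bécache and Prieto [5], and by Halpern and Rauch [16] for Pauli's equations with variable absorption.

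In this paper we answer the question affirmatively in two dimensions. Our strips damp each wave according to its group velocity, and their symbols have poles in the tangential wave number. The main difficulty is the corner. Its equations contain the inverse of the physical symbol at pairs of poles, one from each strip, and this inverse is singular at certain exponentially growing frequencies. We choose the residues so that the singularities cancel while every wave is still absorbed. A family of commuting operators then carries the analysis from constant to variable absorption.

The construction uses three earlier ideas. Defining a layer through the exponents of its modes is due to Hagstrom [12] and to [1]. Doubly indexed corner variables appear in the radiation conditions of Hagstrom and Warburton [13] and of Guddati and Lim [11]. The frequency shift goes back to Kuzuoglu and Mittra [19]. As in [4], we deduce time-domain stability from polynomial bounds in the Laplace domain.

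Section 2 presents the layer. Section 3 treats constant absorption. Section 4 contains the main results, Theorems 4.2 and 4.3, followed by examples. Section 5 gives concluding remarks.

## 2. Cartesian layers with corners

### 2.1. Notation and definitions

#### 2.1.1. The hyperbolic system

We consider
$$
\partial_tu+A_1\partial_1u+A_2\partial_2u=f,\qquad x\in\mathbb R^2, \tag{2.1}
$$
where $A_1,A_2$ are constant Hermitian $n\times n$ matrices, and $u,f$ vanish for $t<0$. Put $A(\lambda)=\lambda_1A_1+\lambda_2A_2$. Our only assumption is that $A(\xi)$ is invertible for $\xi\in\mathbb R^2\setminus\{0\}$. Multiple and crossing eigenvalues are allowed. Fix $\Lambda\ge1$ such that $\|A(\lambda)\|\le\Lambda|\lambda|$ for complex $\lambda$ and $\|A(\xi)^{-1}\|\le\Lambda/|\xi|$ for real $\xi\ne0$.

The Laplace variable $s$ always satisfies $s\neq0$ and $\gamma:=\operatorname{Re}s\ge0$. We write
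$$
L(\lambda)=s+A(\lambda),\qquad X_s=\{\lambda\in\mathbb C^2:\det L(\lambda)=0\},\qquad \theta=\lambda/s .
$$
Given $j\in\{1,2\}$, the other index is denoted by $k$. Unless stated otherwise, positive constants $C,c$ depend only on $A_1,A_2$.

Let $L(\lambda)r=0$ with $r\neq0$. For $w\in\mathbb C$ and $\xi\in\mathbb R^2$ we have $wA(\xi)r=-sr-A(\lambda-w\xi)r$. Hence, on $X_s$,
$$
|s|\le\Lambda|\lambda|,\qquad |w||\xi|\le\Lambda|s|+\Lambda^2|\lambda-w\xi| . \tag{2.2}
$$
Two special cases are
$$
|\lambda_j|\le\Lambda|s|+\Lambda^2|\lambda_k|,\qquad |\operatorname{Im}\lambda|\le\Lambda|s|+\Lambda^2|\operatorname{Re}\lambda| . \tag{2.3}
$$

Set $M_j(\lambda_k)=-A_j^{-1}(s+\lambda_kA_k)$, so that $L=A_j(\lambda_j-M_j)$. For a matrix function $Q=\sum_lQ_l(\lambda_k)\lambda_j^l$ that is polynomial in $\lambda_j$, put $[Q]_j=\sum_lQ_lM_j^l$. This is the remainder of right division by $L$. It is the unique matrix independent of $\lambda_j$ such that $Q=[Q]_j+EL$ with $E$ polynomial in $\lambda_j$.

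#### 2.1.2. Group velocity

By Rellich's theorem [18, Ch. II, §6], in a complex neighborhood of any real $\xi\ne0$ we have $A(\lambda)=\sum_i\kappa_i(\lambda)\Pi_i(\lambda)$. Here the eigenvalues $\kappa_i$ are distinct as holomorphic functions, the eigenprojections $\Pi_i$ are holomorphic, and $\Pi_i(\lambda)^*=\Pi_i(\bar\lambda)$. The one-parameter theorem applies because $A$ is homogeneous. The group velocity of the $i$-th branch is $\nabla\kappa_i$.

**Lemma 2.1.** *There are a scalar polynomial $\Delta$, positive on $\mathbb R^2\setminus\{0\}$, and matrix polynomials $G_1,G_2$, all homogeneous of the same degree $2m$, such that near every real $\xi\neq0$*
$$
G_j=\Delta\sum_i\Pi_iA_j\Pi_i=\Delta\sum_i(\partial_j\kappa_i)\Pi_i .
$$
*In particular, $A(\lambda)$, $G_1(\lambda)$ and $G_2(\lambda)$ commute.*

*Proof.* Differentiating $A\Pi_i=\kappa_i\Pi_i$ and multiplying on the left by $\Pi_i$ gives $\Pi_iA_j\Pi_i=(\partial_j\kappa_i)\Pi_i$. The $\Pi_i$ are algebraic functions of $\lambda_2/\lambda_1$, and analytic continuation permutes them [18, Ch. II, §1]. Hence $\sum_i\Pi_iA_j\Pi_i$ is rational. It has no pole in a real direction, so the two sums have a common homogeneous denominator $d$ without zeros in $\mathbb R^2\setminus\{0\}$. Take $\Delta(\lambda)=d(\lambda)\overline{d(\bar\lambda)}$. ∎

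A *mode* is a pair $(\lambda,r)$ such that $|r|=1$, $L(\lambda)r=0$, and $r$ is an eigenvector of $G_1(\lambda)$ and $G_2(\lambda)$.

### 2.2. The absorption symbols

Using the principal square root, let
$$
z=s+\frac{s}{1+s},\qquad \eta=\frac{s}{\sqrt{1+s}},\qquad \mu=\frac{|s|}{|1+s|}\le1 .
$$
The number $s/(1+s)$ has modulus $\mu$ and real part at least $\mu^2$. Also, $\arg\eta$ is the mean of $\arg s$ and $\arg(s/(1+s))$, so $|\arg\eta|\le\frac\pi2-\frac12\arcsin\mu$. It follows that
$$
|s|\le|z|\le2|s|,\qquad \mu\le|\eta|\le|s|,\qquad \operatorname{Re}z\ge\mu^2,\qquad \operatorname{Re}\eta\ge\tfrac12\mu|\eta| . \tag{2.4}
$$

Put $a=20\Lambda$, $K=10a\Lambda^2$, $J=m+4$, $B_1=\{a,2a\}$ and $B_2=\{a,3a\}$. For $b\in B_j$ define
$$
\chi(w)=\prod_{l=1}^J\Big(1-\frac{w^2}{(lKz)^2}\Big)^{-1},\qquad
h_b(w)=\frac{-s^2}{1+s}\Big(1-\frac{w^2}{(b\eta)^2}\Big)^{-1},
$$
$$
W_{j,b}(\lambda)=\prod_{b'\in B_k}\big(b'^2\lambda_k^2-b^2\lambda_j^2\big)^2 .
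$$
The four ratios $b/b'$ are distinct, so $\sum_{b\in B_j}W_{j,b}>0$ on $\mathbb R^2\setminus\{0\}$. The absorption symbol in direction $j$ is
$$
\nu_j(\lambda)=G_j(\theta)\sum_{b\in B_j}W_{j,b}(\theta)\,\chi(\lambda_k)h_b(\lambda_k). \tag{2.5}
$$
Its eigenvalue on a mode is denoted by $\hat\nu_j$.

The matrix $\nu_j$ is polynomial in $\lambda_j$. In $\lambda_k$ it has at most simple poles, at the distinct points of
$$
Z_j=\{\pm lKz:1\le l\le J\}\cup\{\pm b\eta:b\in B_j\}.
$$
We call the first group *transport poles* and the second *viscous poles*. By (2.4), every $p\in Z_j$ satisfies $|\operatorname{Re}p|\ge\mu^2$ and $|p|\le C|s|$.

Since $G_jW_{j,b}$ has degree $2J$, the remainder $N_j=[\nu_j]_j$ vanishes at $\lambda_k=\infty$. Thus there are matrices $R_p(s)$ and $S_q(s)$ with
$$
N_1(\lambda_2)=\sum_{p\in Z_1}\frac{R_p}{\lambda_2-p},\qquad N_2(\lambda_1)=\sum_{q\in Z_2}\frac{S_q}{\lambda_1-q}. \tag{2.6}
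$$

The next lemma shows where poles of the two symbols can meet on $X_s$. Let
$$
\epsilon=\frac1{4a\Lambda^2},\qquad \mathcal K=\{s:\gamma>2,\ |s|<40a^2\Lambda^2\}.
$$

**Lemma 2.2.** *Let $\lambda\in X_s$, $p\in Z_1$ and $q\in Z_2$ satisfy $|\lambda_1-q|\le\epsilon|q|$ and $|\lambda_2-p|\le\epsilon|p|$. Then $p$ and $q$ are both viscous, and $s\in\mathcal K$.*

*Proof.* If both are transport poles, then $(q,p)=z\xi$ with $\xi$ real and $|\xi|\ge K$. Then (2.2) gives $K\le2\Lambda$, which is false. If exactly one is a transport pole, (2.3) gives $K|s|/2\le(\Lambda+4a\Lambda^2)|s|$, which is also false.

Hence $(q,p)=\eta\xi$ with $\xi$ real and $a\le|\xi|\le4a$. For a unit null vector $r$ of $L(\lambda)$,
$$
\big|(\sqrt{1+s}+A(\xi))r\big|=|A(\xi-\lambda/\eta)r|\le4a\Lambda\epsilon\le1 .
$$
Since $A(\xi)$ is Hermitian and $\operatorname{Re}\sqrt{1+s}>0$, the number $\sqrt{1+s}$ lies within distance $1$ of $[20,4a\Lambda]$. This implies $s\in\mathcal K$. ∎

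### 2.3. The layer equations

Let $\sigma_1(x_1)$ and $\sigma_2(x_2)$ be bounded nonnegative profiles. The unknowns are the $\mathbb C^n$-valued fields $u$, $\phi_p$ for $p\in Z_1$, and $\psi_q$ for $q\in Z_2$. In the Laplace domain the layer reads
$$
su+A_1\Big(\partial_1u+\sigma_1\sum_pR_p\phi_p\Big)+A_2\Big(\partial_2u+\sigma_2\sum_qS_q\psi_q\Big)=f, \tag{2.7a}
$$
$$
(\partial_2-p)\phi_p+\sigma_2\sum_qS_q\zeta_{qp}-u=0, \tag{2.7b}
$$
$$
(\partial_1-q)\psi_q+\sigma_1\sum_pR_p\zeta_{qp}-u=0, \tag{2.7c}
$$
where the corner variables are given by
$$
\zeta_{qp}=-L(q,p)^{-1}(A_1\phi_p+A_2\psi_q). \tag{2.7d}
$$
Only the products $R_pL(q,p)^{-1}$ and $S_qL(q,p)^{-1}$ enter the equations.

**Lemma 2.3.** *These products extend holomorphically to a neighborhood of $\{\gamma\ge0,\ s\ne0\}$.*

*Proof.* By Lemma 2.2, $L(q,p)$ is invertible unless both poles are viscous. In that case the residue of $\nu_1$ at $\lambda_2=p=\pm b\eta$ contains the factor $W_{1,b}(\lambda_1,p)$, which is divisible by $\lambda_1-q$. Hence $R_p=R'(q-M_1(p))$ with $R'$ holomorphic in $s$. Since $L(q,p)=A_1(q-M_1(p))$, we get $R_pL(q,p)^{-1}=R'A_1^{-1}$. The same argument applies to $S_q$. ∎

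With $U=(u,\phi,\psi)$, and allowing sources in all three equations, we write (2.7) as
$$
\mathcal T(s)U:=\mathcal P(\partial)U+\mathcal B(s,\sigma)U=F,\qquad \mathcal P(\partial)=\operatorname{diag}(A(\partial),\partial_2,\partial_1).
$$
The matrix $\mathcal B$ is holomorphic in $s$ and affine in $\sigma$. The domain of $\mathcal T$ is $\{U\in L^2:\mathcal P(\partial)U\in L^2\}$. For real $\xi$,
$$
|\xi_1|(|u|+|\psi|)+|\xi_2|(|u|+|\phi|)\le C|\mathcal P(i\xi)U| . \tag{2.8}
$$

**Remark 2.4 (Modes of the layer).** Let $(\lambda,r)$ be a mode away from the poles, and let $\Sigma_j'=\sigma_j$. Then the homogeneous system (2.7) is solved by
$$
u=r\,e^{\lambda\cdot x-\Sigma_1(x_1)\hat\nu_1-\Sigma_2(x_2)\hat\nu_2},\quad \phi_p=\frac{u}{\lambda_2-p},\quad \psi_q=\frac{u}{\lambda_1-q},\quad \zeta_{qp}=\frac{\phi_p}{\lambda_1-q}.
$$

**Remark 2.5 (Locality).** Reversing the sign of $\sqrt{1+s}$ exchanges the viscous poles $p$ and $-p$, together with their residues. For each such pair, use the unknowns $\phi_p+\phi_{-p}$ and $\sqrt{1+s}\,(\phi_p-\phi_{-p})$, combine the equations in the same way, and do likewise for $\psi$. All coefficients are then rational in $s$, without poles in $\gamma>0$. After clearing denominators, (2.7) is a finite system of partial differential equations in $(t,x)$.

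The fields $\phi$ are needed only where $\sigma_1\ne0$, and the fields $\psi$ only where $\sigma_2\neq0$. Where both profiles vanish, (2.7a) is the original system.

## 3. Stability for constant absorption

Throughout this section $s\notin\mathcal K$. The bounded set $\mathcal K$ is treated by perturbation in Section 4.

### 3.1. Size of the symbols

The definition of $h_b$ and the bound $b\le3a$ give, for $\delta>0$,
$$
|h_b(w)|\le18a^2\mu^2/\delta^2\qquad\text{if } |w|\ge\delta|s|\text{ and }\delta^2|1+s|\ge18a^2. \tag{3.1}
$$

**Lemma 3.1.** *Let $\lambda\in X_s$ and $j\in\{1,2\}$.*

*(a) If $|\lambda_k-p|\le\epsilon|p|$ for some $p\in Z_j$, then $\lambda_j\notin Z_k$ and $\|\nu_k(\lambda)\|\le C\mu^2$.*

*(b) If $|\lambda_k-p|\ge\epsilon|\operatorname{Re}p|$ for all $p\in Z_j$, then $\|\nu_j(\lambda)\|\le C(|s|+|\lambda|)$. If in addition $|\lambda_k|\le K|z|/2$, then $|\chi(\lambda_k)|\le C$ and $|h_b(\lambda_k)|\le C|s|$ for $b\in B_j$.*

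*Proof.* (a) By Lemma 2.2, $|\lambda_j-q|>\epsilon|q|$ for all $q\in Z_k$. Hence $|\chi(\lambda_j)|\le C$ and $|h_b(\lambda_j)|\le C|s|\mu$ for $b\in B_k$. Also $|\theta|\le C$ by (2.3). This proves the claim for bounded $|s|$.

For large $|s|$ we have $|\lambda_j|\ge|s|/(2\Lambda)$. This follows from (2.3) if $p$ is a transport pole, and from $|\lambda|\ge|s|/\Lambda$ and $|\lambda_k|\le C|s|^{1/2}$ if $p$ is viscous. Now apply (3.1).

(b) Suppose first that $|\lambda_k|\le K|z|/2$. Then $|\theta|+|\chi(\lambda_k)|\le C$. One of the two numbers $|\lambda_k\pm b\eta|$ is at least $b|\eta|$, and the other is at least $\epsilon b\operatorname{Re}\eta$. By (2.4),
$$
|h_b(\lambda_k)|\le\frac{|s|\mu|\eta|}{\epsilon\operatorname{Re}\eta}\le C|s| .
$$

Suppose next that $|\lambda_k|>K|z|/2\ge5a|s|$. Then $|\theta|\le C|\lambda_k|/|s|$, and (3.1) gives $|h_b(\lambda_k)|\le C\mu^2$. The $2J$ transport poles are at least $K|z|$ apart. Thus all but at most one lie at distance at least $K|z|/2$ from $\lambda_k$, and hence at distance at least $c|\lambda_k|$. The remaining one lies at distance at least $\epsilon\mu^2$. Therefore
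$$
|\chi(\lambda_k)|\le C\big(|s|/|\lambda_k|\big)^{2J}\big(1+|\lambda_k|/\mu^2\big),
$$
and $\|\nu_j\|\le C(\mu^2+|\lambda_k|)\le C(|s|+|\lambda|)$. ∎

### 3.2. The dispersion relation in the corner

**Lemma 3.2.** *There is $\sigma_0>0$, depending only on $A_1,A_2$, with the following property. Let $\sigma_1,\sigma_2\in[0,\sigma_0]$, and let $(\lambda,r)$ be a mode with $\lambda_2\notin Z_1$, $\lambda_1\notin Z_2$ and*
$$
\operatorname{Re}(\lambda_j-\sigma_j\hat\nu_j)=0,\qquad j=1,2.
$$
*Then $\gamma=0$ and $\sigma_1\sigma_2=0$.*

*Proof.* Put $\alpha=\operatorname{Re}\lambda$, so that $\alpha_j=\sigma_j\operatorname{Re}\hat\nu_j$. We decrease $\sigma_0$ finitely many times below; the constants do not depend on it.

*Step 1: the mode is nearly propagating.* Suppose that $|\lambda_k-p|<\epsilon|\operatorname{Re}p|$ for some $j$ and some $p\in Z_j$. Then $|\alpha_k|\ge\mu^2/2$, whereas Lemma 3.1(a) gives $|\alpha_k|\le C\sigma_0\mu^2$. This is impossible for small $\sigma_0$.

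Hence Lemma 3.1(b) applies to both indices, and $|\alpha|\le C\sigma_0(|s|+|\lambda|)$. Together with (2.2) and (2.3), this yields
$$
|\alpha|\le C\sigma_0|s|,\qquad \Lambda^{-1}\le|\theta|\le2\Lambda .
$$
For any unit null vector $r$ of $L(\lambda)$, the real numbers $v_j=r^*A_jr$ satisfy
$$
1+\theta\cdot v=0,\qquad \gamma+\alpha\cdot v=0 . \tag{3.2}
$$
Thus $\gamma\le C|\alpha|$ and $|\operatorname{Im}\theta|\le C|\alpha|/|s|$. By Lemma 3.1(b), the numbers $g_{j,b}=\chi(\lambda_k)h_b(\lambda_k)$ satisfy $|g_{j,b}|\le C|s|$.

*Step 2: the scalar factors.* We claim that
$$
\operatorname{Re}g_{j,b}\ge\frac{\mu^2}{20}-C|\alpha|,\qquad\text{and}\qquad |g_{j,b}|\le C\mu^2\ \text{ if }|\theta_k|\ge\frac1{2\Lambda}. \tag{3.3}
$$

Assume first that $|\alpha_k|\le1$. Write $g_{j,b}=-s^2/H$, where
$$
H=\chi(\lambda_k)^{-1}\Big(1+s-\frac{\lambda_k^2+(1+2s)\theta_k^2}{b^2}\Big).
$$
Let $d=|\theta_k|/b\le1/10$, $y=|\lambda_k|/b=d|s|$ and $Y=1+y^2$. Since $|\chi(\lambda_k)^{-1}-1|\le4|\theta_k|^2/K^2\le d^2$, we have
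$$
\big|H-(1+s-\lambda_k^2/b^2)\big|\le3d^2+4dy+d^2y^2\le Y/4 .
$$
Using $\operatorname{Re}(-\lambda_k^2)=|\lambda_k|^2-2\alpha_k^2$, we obtain $\operatorname{Re}H\ge Y/2$ and $|H|\le2Y+|s|$. As $1\le Y\le1+|s|^2$,
$$
\operatorname{Re}\frac{|s|^2}{H}\ge\frac{|s|^2Y}{2(2Y+|s|)^2}\ge\frac{|s|^2}{20(1+|s|^2)}\ge\frac{\mu^2}{20}.
$$
Moreover $\big|g_{j,b}-|s|^2/H\big|=2\gamma|g_{j,b}|/|s|\le C|\alpha|$. This gives the first bound in (3.3). The second follows from $|g_{j,b}|\le2|s|^2/Y$.

Assume now that $|\alpha_k|>1$. Then $|s|\ge c/\sigma_0$, so (3.1) gives the second bound in (3.3) for both indices. If $|\theta_j|\ge1/(2\Lambda)$, that bound yields $|\alpha_k|\le\sigma_0\|\nu_k\|\le C\sigma_0<1$, a contradiction. Therefore $|\theta_j|<1/(2\Lambda)$, and so $|\theta_k|\ge1/(2\Lambda)$. Consequently $|g_{j,b}|+\mu^2\le C\le C|\alpha|$, which implies the first bound.

*Step 3: the group velocity.* The point $\theta$ is within $C\sigma_0$ of a fixed real annulus. The decomposition of Section 2.1.2 therefore holds at $\theta$, with uniformly bounded derivatives. Each $\Pi_i(\theta)$ commutes with $L(\lambda)$ and $G_j(\theta)$. So, without changing $\hat\nu_1,\hat\nu_2$, we may assume that $r=\Pi_i(\theta)r$ for some $i$. Since $\Pi_i(\theta)^*r=r+O(|\operatorname{Im}\theta|)$,
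$$
\partial_j\kappa_i(\theta)=r^*\Pi_i(\theta)A_jr=v_j+O(|\alpha|/|s|).
$$
Define
$$
w_j=\sum_{b\in B_j}(\Delta W_{j,b})(\operatorname{Re}\theta)\,\max\{\operatorname{Re}g_{j,b},\ \mu^2/20\}.
$$
Lemma 2.1, (2.5), (3.3) and the bound $|g_{j,b}|\le C|s|$ give
$$
\operatorname{Re}\hat\nu_j=w_jv_j+O(|\alpha|),\qquad w_j\ge c\mu^2 . \tag{3.4}
$$

If $|\theta_k|\ge1/(2\Lambda)$, then $w_j\le C\mu^2\le Cw_k$. Otherwise $|\theta_kv_k|\le1/2$, and (3.2) gives $|v_j|\ge1/(4\Lambda)$, so that $|v_k|\le C|v_j|$. In both cases
$$
w_j|v_1v_2|\le C(w_1v_1^2+w_2v_2^2). \tag{3.5}
$$

*Step 4: the energy balance.* By (3.4), $|\alpha|\le2\sum_j\sigma_jw_j|v_j|$ for small $\sigma_0$. Let $E=\sum_j\sigma_jw_jv_j^2$. Then (3.2), (3.4) and (3.5) give
$$
0=\gamma+\alpha\cdot v\ge\gamma+E-C\Big(\sum_j\sigma_jw_j|v_j|\Big)\Big(\sum_l\sigma_l|v_l|\Big)\ge\gamma+(1-C\sigma_0)E .
$$
Hence $\gamma=E=0$. Since $v\neq0$ by (3.2), one of the $\sigma_j$ vanishes. ∎

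**Remark 3.3 (Absorption).** Let $s=i\omega$ and let $\lambda$ be purely imaginary. Then (3.4) reads $\operatorname{Re}\hat\nu_j=w_jv_j$, where $v$ is the group velocity and $w_j\ge c\,\omega^2/(1+\omega^2)$. By Remark 2.4, every wave that enters a strip decays as it crosses it, whatever the sign of its slowness.

### 3.3. Reduction to commuting operators

We must also exclude growing solutions carried by the auxiliary fields. To this end we write (2.7) as an evolution in $x_1$. For $V=(u,(\psi_q)_q)$ define
$$
D_2V=\Big(\partial_2u+\sigma_2\sum_qS_q\psi_q,\ \big(M_2(q)\psi_q-A_2^{-1}A_1u\big)_q\Big),\qquad D_1V=-A_1^{-1}(sV+A_2D_2V).
$$
Here $n\times n$ matrices act on each block of $V$. The $q$-th block of $D_1V$ equals $q\psi_q+u$.

Equations (2.7b) and (2.7d) state that $(D_2-p)(\phi_p,(\zeta_{qp})_q)=V$. The operator $D_2-p$ is invertible exactly when the corresponding diagonal block of $\mathcal T$ is, namely
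$$
\Phi_p=\partial_2-p+\sigma_2T_p,\qquad T_p=-\sum_qS_qL(q,p)^{-1}A_1 .
$$
If all $\Phi_p$ are invertible, the remaining equations become
$$
(\partial_1-D_1+\sigma_1\mathcal N)V=(A_1^{-1}f,0),\qquad \mathcal N=\sum_pR_p(D_2-p)^{-1}. \tag{3.6}
$$
Up to the factor $\operatorname{diag}(A_1,I)$, the operator in (3.6) is the Schur complement of the $\phi$-block in $\mathcal T$. There is an analogous reduction with the two directions exchanged.

For a matrix polynomial $Q=\sum Q_{il}\lambda_1^i\lambda_2^l$, write $Q(D)=\sum Q_{il}D_1^iD_2^l$.

**Lemma 3.4.** *Let the components of $V$ lie in a space $\mathcal F$, in one of two settings:*

- *$\mathcal F=H^\infty(\mathbb R)$, and $\sigma_2$ is smooth with all derivatives bounded;*
- *$\mathcal F=\mathbb C$, $\sigma_2$ is constant, and $\partial_2$ is replaced by $i\xi_2$.*

*Then $D_1,D_2,G_1(D),G_2(D)$ commute. If all $D_2-p$ are invertible, then $\mathcal N=\nu_1(D)$. In particular, $\mathcal N$ commutes with these four operators.*

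*Proof.* Let $Q=[Q]_2+EL$ and $Q'=[Q']_2+E'L$, where $Q'$ commutes with $L$. Then
$$
QQ'=[Q]_2[Q']_2+([Q]_2E'+EQ')L,
$$
so $[QQ']_2=[Q]_2[Q']_2$. By Lemma 2.1, the matrices $M_2=[\lambda_2]_2$, $[G_1]_2$, $[G_2]_2$ and $N_2$ therefore commute.

Let $\mathcal M$ be the space of rational row vectors $g(\lambda_1)$ whose finite poles are simple and lie in $Z_2$. Let $\mathcal E$ be the space of linear maps $\ell:\mathcal M\to\mathcal F$ such that
$$
\ell(gM_2)=\partial_2\ell(g)+\sigma_2\ell(gN_2)\qquad\text{for all polynomial }g. \tag{3.7}
$$
Applying $\ell$ to matrices row by row, put $u=\ell(I)$ and $\psi_q=\ell((\lambda_1-q)^{-1}I)$. The leading coefficient of $M_2$ is invertible, and $N_2$ vanishes at infinity. Hence (3.7) with $g=\lambda_1^iI$ determines $\ell(\lambda_1^{i+1}I)$ recursively and imposes no other condition. Thus $\ell\mapsto V=(u,\psi)$ is a bijection.

A polynomial matrix $Q(\lambda_1)$ that commutes with $M_2$ and $N_2$ acts on $\mathcal E$ by sending $\ell$ to the map $g\mapsto\ell(gQ)$. Commuting matrices give commuting operators. By (2.6) and (3.7), $M_2$ acts as $D_2$. Since $s+A_1\lambda_1+A_2M_2=0$, the scalar $\lambda_1$ acts as $D_1$.

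Consequently, for any matrix polynomial $Q(\lambda)$, the blocks of $Q(D)V$ are $\ell([Q]_2)$ and $\ell((\lambda_1-q)^{-1}[Q]_2)$. In particular $[G_j]_2$ acts as $G_j(D)$, which proves the first claim. Also $Q(D)=0$ whenever $Q=EL$.

Finally, let $\pi(\lambda_2)=\prod_{p\in Z_1}(\lambda_2-p)$. The polynomial $\pi(\nu_1-N_1)$ has the form $EL$. Hence $(\pi\nu_1)(D)=\mathcal N\pi(D_2)$, which is the second claim. ∎

**Theorem 3.5.** *Let $\sigma_0$ be sufficiently small. Let $\sigma_1,\sigma_2\in[0,\sigma_0]$ be constant, let $s\notin\mathcal K$, and replace $\partial$ by $i\xi$ with $\xi\in\mathbb R^2$. Then the diagonal $\phi$- and $\psi$-blocks of $\mathcal T$ are invertible. If $\gamma>0$ or $\sigma_1\sigma_2>0$, so is $\mathcal T$. The inverses are bounded uniformly in $\xi$ on compact sets of such $(s,\sigma)$.*

*Proof.* Let $V\ne0$ be a common eigenvector of $D_1,D_2,G_1(D),G_2(D)$, with $D_jV=\lambda_jV$. Its nonzero blocks, once normalized, are modes with the same eigenvalues. Moreover $(\lambda_1-q)\psi_q=u$. If $\lambda_1\notin Z_2$, then $u\ne0$, and the first block of $D_2V=\lambda_2V$ gives
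$$
\lambda_2-\sigma_2\hat\nu_2=i\xi_2 . \tag{3.8}
$$

If $D_2-p$ were singular, its kernel would contain such a $V$, with $\lambda_2=p$. Lemma 3.1(a) would give $\lambda_1\notin Z_2$ and $|\hat\nu_2|\le C\mu^2$. For small $\sigma_0$, (3.8) then contradicts $|\operatorname{Re}p|\ge\mu^2$. So the $\phi$-block is invertible, and likewise the $\psi$-block.

If $\mathcal T$ is singular, Lemma 3.4 lets us choose $V$ in the kernel of $i\xi_1-D_1+\sigma_1\mathcal N$. Then $\lambda_2\notin Z_1$ and $\lambda_1-\sigma_1\hat\nu_1=i\xi_1$. Lemma 3.1(a) excludes $\lambda_1\in Z_2$ in the same way as before. Hence (3.8) holds, and Lemma 3.2 gives $\gamma=0$ and $\sigma_1\sigma_2=0$.

Uniformity in $\xi$ is clear for the diagonal blocks. If it failed for $\mathcal T$, there would be unit vectors $U$ with $\mathcal TU\to0$ along a sequence on which $|\xi|\to\infty$, say $|\xi_1|\to\infty$. By (2.8), $u$ and $\psi$ tend to $0$. The bound for the $\phi$-block then gives $\phi\to0$, a contradiction. ∎

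We call a quantity *polynomially bounded* if, for $\gamma>0$, it is at most $C(|s|+1/\gamma)^{n_0}$, where $C$ and the integer $n_0$ depend only on $A_1,A_2$.

**Corollary 3.6.** *For $s\notin\mathcal K$, the matrix $\mathcal B$ and the inverses in Theorem 3.5 are polynomially bounded, uniformly in $\xi$ and $\sigma\in[0,\sigma_0]^2$.*

*Proof.* Take the supremum of their norms over $\xi$, $\sigma$ and all $s\notin\mathcal K$ with $\gamma>0$ and $|s|+1/\gamma\le\rho$. It is finite by Theorem 3.5. It is a semialgebraic function of $\rho$ by the Tarski–Seidenberg theorem. A semialgebraic function of one variable grows at most like a power at infinity [7, §2.6]. ∎

## 4. Stability and convergence for variable absorption

### 4.1. A one-dimensional lemma

**Lemma 4.1.** *Let $D$ be a closed, densely defined operator on a Hilbert space $\mathcal H$, and let $\mathcal N$ be bounded with $\mathcal ND\subset D\mathcal N$. Suppose that for all $\xi\in\mathbb R$ and $\tau\in[0,\sigma_0]$ the operator $\mathcal R_\tau(\xi)=(i\xi-D+\tau\mathcal N)^{-1}$ exists, with*
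$$
\|\mathcal R_\tau(\xi)\|\le\frac{\beta_\tau}{1+|\xi|},\qquad 1\le\beta_\tau\le\beta .
$$
*Then its inverse Fourier transform $\Gamma_\tau$ satisfies*
$$
\|\Gamma_\tau(x)\|\le C\beta_\tau^2\log(e+1/|x|)\,e^{-|x|/(2\beta_\tau)}. \tag{4.1}
$$
*For every measurable $\sigma:\mathbb R\to[0,\sigma_0]$, the operator $\mathcal S_\sigma=\partial_x-D+\sigma\mathcal N$, with domain $H^1(\mathbb R;\mathcal H)\cap L^2(\mathbb R;\operatorname{dom}D)$, is invertible on $L^2(\mathbb R;\mathcal H)$. Its inverse has norm at most $C\beta^3$ and, for any $\tau\in[0,\sigma_0]$, has the kernel*
$$
\exp\Big(\mathcal N\int_{x'}^x(\tau-\sigma)\Big)\,\Gamma_\tau(x-x'). \tag{4.2}
$$
*Here $C$ is an absolute constant.*

*Proof.* By a Neumann series, $\mathcal R_\tau$ extends to the strip $|\operatorname{Im}\xi|\le1/(2\beta_\tau)$ with twice the bound. Shift the Fourier integral to the edge of the strip on which $e^{i\xi x}$ is small. Estimate it directly for $|\operatorname{Re}\xi|\le1/|x|$, and elsewhere integrate by parts using $\partial_\xi\mathcal R_\tau=-i\mathcal R_\tau^2$. This gives (4.1).

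Since $\partial_\tau\mathcal R_\tau=-\mathcal N\mathcal R_\tau^2$, integration by parts also gives $\partial_\tau\Gamma_\tau(x)=-x\mathcal N\Gamma_\tau(x)$. Thus $\Gamma_\tau(x)=e^{-\tau x\mathcal N}\Gamma_0(x)$, and (4.2) does not depend on $\tau$. For each pair $x\ne x'$, choose $\tau$ to be the mean of $\sigma$ between $x'$ and $x$. The exponential factor in (4.2) then disappears. By (4.1) and Young's inequality, the kernel defines an operator $\mathcal G$ of norm at most $C\beta^3$.

By Plancherel's theorem, $\mathcal S_0$ is invertible with kernel $\Gamma_0$. If $V$ has compact support and $\Sigma'=\sigma$, then $\mathcal S_0(e^{\Sigma\mathcal N}V)=e^{\Sigma\mathcal N}\mathcal S_\sigma V$. Hence $V=\mathcal G\mathcal S_\sigma V$, and by density this holds on the whole domain. The same a priori bound holds for the profiles $t\sigma$, $0\le t\le1$. The method of continuity shows that $\mathcal S_\sigma$ is onto. ∎

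### 4.2. Stability and perfect matching

We can now state the first main result.

**Theorem 4.2.** *There is $\sigma_0>0$, depending only on $A_1,A_2$, such that the following holds for all measurable profiles $\sigma_1,\sigma_2:\mathbb R\to[0,\sigma_0]$.*

*(a) Let $\Omega$ be $\mathbb R^2$ or, if the profiles are periodic, the corresponding torus. For every $s$ with $\gamma>0$, the operator $\mathcal T(s)$ is invertible on $L^2(\Omega)$, and*
$$
\|\mathcal T(s)^{-1}\|\le C(|s|+1/\gamma)^{n_0}. \tag{4.3}
$$
*Consequently, for a source $F$ that vanishes for $t<0$, the causal solution satisfies*
$$
\|U\|_{L^2((0,T)\times\Omega)}\le C(1+T)^{n_0}\sum_{l=0}^{n_0}\|\partial_t^lF\|_{L^2(\mathbb R\times\Omega)}\qquad\text{for all }T>0 . \tag{4.4}
$$
*The constants do not depend on the profiles or on the periods.*

*(b) Let $\Omega=\mathbb R^2$, and let $\sigma_j$ vanish on an interval $I_j$. If $F=(f,0,0)$ is supported in $\Omega_0=I_1\times I_2$, then on $\Omega_0$ the field $u$ equals the solution of (2.1).*

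*Proof.* (a) We begin with $\Omega=\mathbb R^2$.

*Step 1: $s\in\mathcal K$.* For $\sigma=0$ the operator $\mathcal T$ is triangular, with diagonal entries $L(\partial)$, $\partial_2-p$ and $\partial_1-q$. Its inverse is uniformly bounded on $\mathcal K$. By Lemma 2.3, $\|\mathcal B(s,\sigma)-\mathcal B(s,0)\|\le C\sigma_0$ there. A Neumann series gives (4.3) for small $\sigma_0$. In Steps 2–4 we assume $s\notin\mathcal K$.

*Step 2: the auxiliary block.* Apply Lemma 4.1 with $D=p$ and with $T_p$ in place of $\mathcal N$. By Corollary 3.6, $\Phi_p$ has a polynomially bounded inverse on $L^2(\mathbb R)$ for every profile $\sigma_2$. Hence the operator $\mathcal N$ in (3.6) is defined and polynomially bounded.

The operator $D_1$ is closed on the domain $\{u\in H^1,\ \psi\in L^2\}$, and we claim that $\mathcal ND_1\subset D_1\mathcal N$. For smooth $\sigma_2$ with bounded derivatives, $(D_2-p)^{-1}$ preserves $H^\infty$, which is a core for $D_1$. The claim then follows from Lemma 3.4. For measurable $\sigma_2$, use mollified profiles. They change $D_1$ and $D_2$ by uniformly bounded operators that tend to zero strongly. The resolvents $(D_2-p)^{-1}$ are uniformly bounded, so they and $\mathcal N$ converge strongly. The claim passes to the limit because $D_1$ is closed.

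*Step 3: one variable profile.* Let $\sigma_1$ be constant, and replace $\partial_1$ by $i\xi_1$. Eliminating $\psi$ gives the analogue of (3.6) in the variable $x_2$. Its two coefficient matrices commute by Lemma 3.4. For constant $\sigma_2$, its resolvent is a block of the inverse matrix in Theorem 3.5, multiplied by $\operatorname{diag}(A_2,I)$.

Corollary 3.6, the identity $\mathcal P\mathcal T^{-1}=I-\mathcal B\mathcal T^{-1}$ and (2.8) verify the hypothesis of Lemma 4.1. The constant $\beta$ is polynomially bounded and independent of $\xi_1$. By that lemma and block elimination, $\mathcal T$ has a polynomially bounded inverse on $L^2(\mathbb R_{x_2})$ for every profile $\sigma_2$.

*Step 4: two variable profiles.* Apply Lemma 4.1 to (3.6), with $\mathcal H=L^2(\mathbb R_{x_2})$. Step 2 gives the commutation. Step 3, together with (2.8) and Plancherel's theorem in $x_2$, gives the resolvent bound with a polynomially bounded $\beta$. Block elimination now proves (4.3) in the plane.

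*Step 5: the torus and the time domain.* For periodic profiles, the Floquet transform writes $\mathcal T$ as the direct integral of the operators $\mathcal T+\mathcal P(i\vartheta)$ on the torus. These have inverses satisfying (4.3) for almost every quasi-momentum $\vartheta$. Since $\mathcal P(i\vartheta)$ is a bounded matrix depending continuously on $\vartheta$, the same holds at $\vartheta=0$.

The inverse $\mathcal T(s)^{-1}$ is holomorphic for $\gamma>0$. The Paley–Wiener theorem gives causality, and Plancherel's theorem on the line $\gamma=1/(1+T)$ gives (4.4).

(b) Let $\gamma>0$ and $s\notin\mathcal K$. For $x_1,x_1'\in I_1$, the kernel (4.2) of (3.6) equals $\Gamma_0(x_1-x_1')$. Hence $u$ is unchanged on $I_1\times\mathbb R$ when $\sigma_1$ is replaced by zero. With the directions exchanged, the same argument allows us to replace $\sigma_2$ by zero as well. Thus $u=L(\partial)^{-1}f$ on $\Omega_0$. The identity extends to $s\in\mathcal K$ by holomorphy. ∎

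### 4.3. Truncation of the layer

We obtain a bounded computational domain by identifying opposite outer edges of the layer. The second main result bounds the resulting error.

**Theorem 4.3.** *Fix a bounded rectangle $\Omega_0=I_1\times I_2$ and numbers $0<\sigma_*\le\sigma_0$, $\ell_*>0$ and $0<\omega_1<\omega_2$. There are $C,\delta,P_0>0$, depending only on these data and on $A_1,A_2$, with the following property.*

*Let $P\ge P_0$. Let each $\sigma_j:\mathbb R\to[0,\sigma_0]$ be $P$-periodic, vanish on $I_j$, and equal $\sigma_*$ outside a set of measure at most $\ell_*$ in each period. Let $f$ be supported in $\Omega_0$, and let $u_P$ be the first component of the solution of (2.7) on $\mathbb R^2/P\mathbb Z^2$. Then*
$$
\|u_P-L(\partial)^{-1}f\|_{L^2(\Omega_0)}\le Ce^{-\delta P}\|f\|_{L^2}
$$
*for all $s$ with $0<\gamma\le1$ and $\omega_1\le|s|\le\omega_2$.*

*Proof.* The closure of this set of $s$ is compact and does not meet $\mathcal K$. On it, Theorem 3.5 bounds uniformly the inverses of the diagonal blocks for all constant $\sigma$, and the inverse of $\mathcal T$ for $\sigma=(\sigma_*,\sigma_*)$. By Step 2 of the preceding proof, the operators $\mathcal N$ used in Steps 3 and 4 are uniformly bounded as well.

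We repeat those two steps, now taking $\tau=\sigma_*$ in (4.2). The profiles satisfy
$$
\Big|\int_{x'}^x(\sigma_*-\sigma_j)\Big|\le\sigma_0\ell_*\big(1+|x-x'|/P\big).
$$
In Step 3 with $\sigma_1=\sigma_*$, the constant $\beta_{\sigma_*}$ is uniformly bounded. For $P\ge P_0$, the kernel (4.2) is therefore bounded by
$$
C\log(e+1/|x-x'|)\,e^{-\delta|x-x'|},
$$
uniformly in $s$, $\xi_1$ and $P$. This bounds $\beta_{\sigma_*}$ uniformly in Step 4. After adjusting $C$, $\delta$ and $P_0$, the kernel of (3.6) obeys the same estimate.

Let $U$ solve (2.7) in the plane, with the periodic profiles and the single source $f$. The kernel estimate and its counterpart in $x_2$ give
$$
\|u\|_{L^2(\Omega_0+P\mathbf n)}\le Ce^{-\delta P\max(|n_1|,|n_2|)}\|f\|_{L^2},\qquad \mathbf n=(n_1,n_2)\in\mathbb Z^2\setminus\{0\}.
$$

For fixed $\gamma>0$, all components of $U$ decay exponentially. Indeed, conjugating $\mathcal T$ by $e^{\epsilon'\min(|x|,R)}$ perturbs it by $O(\epsilon')$, uniformly in $R$. Hence $\sum_{\mathbf n}U(\cdot+P\mathbf n)$ converges and is the unique solution on the torus. By Theorem 4.2(b), the term $\mathbf n=0$ equals the exact solution on $\Omega_0$. Summing the remaining terms proves the estimate. ∎

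**Remark 4.4 (Long times and thin layers).** The constants in Theorem 4.3 stay bounded as $\gamma\downarrow0$. The estimate therefore holds up to real frequencies, where an undamped periodic box has resonances. The width $P$ may be measured in a stretched coordinate, because a real change of each variable $x_j$ outside $I_j$ does not affect the solution in $\Omega_0$.

### 4.4. Practical examples

#### 4.4.1. Anisotropic elastodynamics

Consider $\partial_t^2\mathbf d-\mathcal C(\partial)\mathbf d=\mathbf f$. Here $\mathcal C(\xi)$ is the Christoffel matrix divided by the density. It is quadratic in $\xi$ and positive definite for real $\xi\ne0$. The displacement $\mathbf d$ may have two or three components.

A quadratic matrix polynomial that is positive semidefinite on the real line factors there as $E^*E$, with $E$ square and of degree at most one [21]. After homogenizing, $\mathcal C(\xi)=E(\xi)^*E(\xi)$ with $E(\xi)=\xi_1E_1+\xi_2E_2$ and complex matrices $E_j$. Then $u=(\partial_t\mathbf d,-E(\partial)\mathbf d)$ solves (2.1) with
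$$
A_j=\begin{pmatrix}0&E_j^*\\E_j&0\end{pmatrix},\qquad f=(\mathbf f,0).
$$
The matrix $A(\xi)$ is invertible for real $\xi\ne0$, because $\mathcal C(\xi)$ is. Theorems 4.2 and 4.3 therefore hold for every strongly elliptic stiffness tensor, in any orientation relative to the rectangle.

#### 4.4.2. Acoustics in an oblique flow

For a constant Mach vector $\mathbf M$ with $|\mathbf M|<1$, take
$$
A(\xi)=(\mathbf M\cdot\xi)I+\begin{pmatrix}0&\xi_1-i\xi_2\\ \xi_1+i\xi_2&0\end{pmatrix}.
$$
Its eigenvalues $\mathbf M\cdot\xi\pm|\xi|$ are nonzero for $\xi\neq0$. The first component of $u$ solves the convected wave equation, and both theorems apply for any flow direction.

## 5. Concluding remarks

We have constructed a local Cartesian PML, including its corner equations, for every two-dimensional constant-coefficient symmetric hyperbolic system without zero wave speeds. It is perfectly matched and stable for arbitrary absorption profiles below a fixed threshold. Its periodic truncation converges exponentially on compact bands of nonzero frequencies. In two dimensions, backward waves therefore obstruct the classical coordinate stretching but not Cartesian perfect matching itself.

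The stability estimate allows polynomial growth in time and a finite loss of time derivatives. We have not optimized $\sigma_0$ or the number of auxiliary fields, and we have not tested the layer numerically. Other outer boundary conditions, scatterers inside the rectangle, and edges in three dimensions are not covered by the analysis.
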